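\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Wcal}{\mathscr{W}}
\newcommand{\kb}{\overline{\kappa}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Discrete restriction for polynomial curves]{Discrete restriction for polynomial curves and Vojta's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce Bourgain's conjectured $L^8$ estimate for the periodic Airy equation from Vojta's height inequality, a proof of which has just appeared in a preprint of OpenAI. More generally, we obtain the discrete restriction estimate with the optimal exponent for every integer polynomial curve. The proof bounds the number of representations of a vector as a sum of points of the curve, outside a fixed hypersurface, and then removes the hypersurface by an induction on congruence classes.
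\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Write $e(x)=e^{2\pi i x}$ and $\T=\R/\Z$. In his 1993 work on the periodic KdV equation, Bourgain \cite{BourgainKdV} conjectured that
\begin{equation}\label{EqBourgain}
\Big\|\sum_{|n|\le N}a_n\,e(nx+n^3t)\Big\|_{L^8(\T^2)}\ll_\eps N^\eps\|a\|_2
\end{equation}
for every $\eps>0$ and all complex coefficients $a_n$, where $\|a\|_2^2=\sum|a_n|^2$. We derive \eqref{EqBourgain}, and its analogue for any polynomial curve, from Vojta's inequality for rational points over $\Q$.

Vojta's inequality is stated as Theorem \ref{ThmVojta} below, and we quote it from the preprint \cite{OpenAI} of December 2026. We have not checked that preprint. A reader who does not wish to rely on it should read the results of this section as implications with Theorem \ref{ThmVojta} as hypothesis. All other inputs are published results.

\begin{theorem}\label{ThmIntro}
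Let $\varphi_1,\dots,\varphi_r\in\Z[z]$ have degrees $1\le k_1<\dots<k_r$. Put $\Phi=(\varphi_1,\dots,\varphi_r)$ and $K=k_1+\dots+k_r$. For an integer $N\ge1$ and complex numbers $a_n$, consider the function
$$
F(\alpha)=\sum_{|n|\le N}a_n\,e(\alpha\cdot\Phi(n)),\qquad \alpha\in\T^r.
$$
\begin{itemize}
\item[(i)] For all $p\ge2$ and $\eps>0$,
$$
\|F\|_{L^p(\T^r)}\ll_{\Phi,p,\eps}N^\eps\big(1+N^{1/2-K/p}\big)\|a\|_2 .
$$
\item[(ii)] If $\Phi(z)=(z,P(z))$ with $\deg P\ge3$, then for all $p>2K$,
$$
\|F\|_{L^p(\T^2)}\ll_{P,p}N^{1/2-K/p}\|a\|_2 .
$$
\end{itemize}
\end{theorem}

We prove this in Section \ref{SecApplications}, using Theorems \ref{ThmFibres} and \ref{ThmMain}. Both terms in (i) are needed: for the first take a single frequency, and for the second take all $a_n=1$ and $|\alpha_j|\le cN^{-k_j}$ with $c$ small. Asking for distinct degrees is no restriction, since the norm of $F$ depends only on the $\Q$-span of the $\varphi_j$ modulo constants.

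The case $k=3$ of our first corollary is \eqref{EqBourgain}. The second gives the corresponding Strichartz estimates.

\begin{corollary}\label{CoroBourgain}
For every $k\ge3$ and $\eps>0$,
$$
\Big\|\sum_{|n|\le N}a_n\,e(nx+n^kt)\Big\|_{L^{2k+2}(\T^2)}\ll_{k,\eps}N^\eps\|a\|_2 .
$$
\end{corollary}

\begin{corollary}\label{CoroAiry}
Let $u$ solve $\partial_tu+\partial_x^3u=0$ on $\R/2\pi\Z$ with initial datum $u_0$. For every $\eps>0$ and $8<p<\infty$,
$$
\|u\|_{L^8([0,2\pi]^2)}\ll_\eps\|u_0\|_{H^\eps}\qquad\text{and}\qquad
\|u\|_{L^p([0,2\pi]^2)}\ll_p\|u_0\|_{H^{1/2-4/p}} .
$$
\end{corollary}

The implied constants are not effective. We do not address the finer question of removing the factor $N^\eps$ for $p<2K$.

The central object in the proof is the \emph{sum map}
$$
\pi_\Phi:\A^K\to\A^r,\qquad \pi_\Phi(x_1,\dots,x_K)=\Phi(x_1)+\dots+\Phi(x_K).
$$
In Section \ref{SecFibres} we show that its generic fibre has non-negative logarithmic Kodaira dimension, leaving aside the case $k_j=j$, where (i) is already known. In Section \ref{SecArithmetic} we show that for any polynomial map with this property, all fibres have $O(N^\eps)$ integer points of size at most $N$ outside one fixed hypersurface. This yields a multilinear form of (i). The degree of the hypersurface depends on $\eps$ in an unknown way, but it does not depend on $N$, and that is enough to recover the linear estimate.

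\subsection{Previous work}
Bourgain \cite{BourgainKdV} proved \eqref{EqBourgain} with $L^6$ in place of $L^8$. For the same curve, the bound in Theorem \ref{ThmIntro}(i) was proved for $p\ge14$ by Hu and Li \cite{HuLi} in 2013, for $p\ge12$ by Lai and Ding \cite{LaiDing} in 2018, and for $p\ge10$ by Hughes and Wooley \cite{HuWo} in 2022. We know of no earlier derivation of the critical case $p=8$, conditional or not.

The problem for general exponents $k_1,\dots,k_r$ was studied by Wooley \cite{WooleyRestriction}. For the curve $(n,n^2,\dots,n^r)$ it was solved by Bourgain, Demeter and Guth \cite{BDG}; see also \cite{WooleyNested}. Those proofs exploit the fact that the translations $n\mapsto n+h$ act on the curve by affine maps. The curve $(n,n^3)$ has no such symmetry.

Several ideas in our argument come from elsewhere. Silverman \cite{Silverman} interpreted Vojta's inequality on blow-ups as a bound for greatest common divisors. McKinnon \cite{McKinnon} applied it to the blow-up of a diagonal in order to count rational points on a fixed variety of non-negative Kodaira dimension. We need uniformity in a family, and for this we use fibre powers, as in the work of Caporaso, Harris and Mazur \cite{CHM} and of Abramovich \cite{Abramovich}. The auxiliary prime is chosen as in Heath-Brown's determinant method \cite{HB}. The passage from multilinear to linear estimates is a congruence version of the argument of Bourgain and Guth \cite{BG}. The deduction of (ii) from (i) follows Bourgain's $\eps$-removal method \cite{BourgainSquares}, which Henriot and Hughes \cite{HeHu} developed for higher powers. Vojta's inequality has also been applied recently to another conjecture of Bourgain, concerning the two-torus \cite{TwoTorus}.

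\subsection{Additional motivation}
At the exponent $p=2K$, Theorem \ref{ThmIntro} is a statement about Diophantine equations with variables in an arbitrary set. For instance, it shows that for every $B\subseteq\{1,\dots,N\}$ the system
$$
x_1+\dots+x_4=y_1+\dots+y_4,\qquad x_1^3+\dots+x_4^3=y_1^3+\dots+y_4^3
$$
has $O_\eps(N^\eps|B|^4)$ solutions in $B$. The solutions with $x_i=y_i$ already number $|B|^4$. When $B$ is the whole interval, the bound follows from classical divisor estimates. The difficulty lies in sparse sets.

\section{The fibres of the sum map}\label{SecFibres}

Varieties are geometrically integral. Let $U$ be a complex variety. Choose a proper birational morphism $U'\to U$ with $U'$ smooth and quasi-projective, and a smooth projective compactification $X$ of $U'$ whose boundary $D$ has simple normal crossings. The \emph{logarithmic Kodaira dimension} $\kb(U)$ is the Iitaka dimension of $K_X+D$; it does not depend on the choices \cite[Chapter 11]{Iitaka}. Thus $\kb(U)\ge0$ means that some positive multiple of $K_X+D$ has a non-zero section. One says that $U$ is of \emph{log general type} if $\kb(U)=\dim U$.

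We call a complex point of a variety over $\Q$ \emph{generic} if it lies in no proper closed subset defined over $\Q$. Any two generic points are conjugate under $\mathrm{Aut}(\C)$. Hence, for a morphism defined over $\Q$, the fibres over generic points all have the same invariants. For vectors, $|\cdot|$ is the maximum norm.

\begin{theorem}\label{ThmFibres}
Let $\Phi$ and $K$ be as in Theorem \ref{ThmIntro}, and assume that $K>r(r+1)/2$. Then $\pi_\Phi$ is dominant, and for generic $b\in\C^r$ every irreducible component of $\pi_\Phi^{-1}(b)$ has $\kb\ge0$.
\end{theorem}

\begin{remark}
The number of summands cannot be increased in general. For $b\ne0$ and $k\ge2$, adjunction shows that the hypersurface $x_1^k+\dots+x_{k+1}^k=b$ has $\kb=-\infty$.
\end{remark}

\begin{remark}
Adjunction would also prove the theorem if the fibres were smooth at infinity, with smooth boundary. This fails already for $\Phi=(z,z^3)$, where the boundary is a triangle of lines. We avoid studying the singularities by estimating a volume instead.
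\end{remark}

The volume estimate is the next lemma. Its proof adapts to $\C$ the treatment of the singular integral for incomplete polynomials by Arkhipov, Chubarikov and Karatsuba \cite[Chapter 1]{ACK}. Finer results on complex oscillatory integrals are due to Wright \cite{Wright}.

\begin{lemma}\label{LemmaVolume}
If $K>r(r+1)/2$, then for $R\ge2$,
$$
\mathrm{vol}\{x\in\C^K:\ |x|\le R,\ |\pi_\Phi(x)|\le1\}\ll_\Phi(\log R)^{K+2}.
$$
\end{lemma}

\begin{proof}
Fix a smooth function $\chi:\C\to[0,1]$ which equals $1$ for $|z|\le1$ and vanishes for $|z|\ge2$. For $\alpha\in\C^r$ put
$$
f_\alpha=\sum_j\alpha_j\varphi_j,\qquad I(\alpha)=\int_\C\chi(z/R)\,e(\mathrm{Re}\,f_\alpha(z))\,d\mathrm{vol}(z).
$$
Majorize the indicator function of the unit polydisc of $\C^r$ by a non-negative Schwartz function whose Fourier transform is supported in $|\alpha|\le1$. By Fourier inversion, the volume in question is
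\begin{equation}\label{EqFourier}
\ll\int_{|\alpha|\le1}|I(\alpha)|^K\,d\mathrm{vol}(\alpha).
\end{equation}
For $0<|\alpha|\le1$, let $\rho(\alpha)$ be the largest $\rho\in(0,R]$ for which some $z$ with $|z|\le2R$ satisfies
\begin{equation}\label{EqRho}
|f_\alpha^{(i)}(z)|\le\rho^{-i}\qquad\text{for all }i\ge1.
\end{equation}
Taking $z=0$ shows that $\rho(\alpha)\gg1$.

We first prove that
\begin{equation}\label{EqOsc}
|I(\alpha)|\ll\rho(\alpha)^2\log R .
\end{equation}
Write $f=f_\alpha$, and let $\delta(z)$ be the minimum of $R$ and the distances from $z$ to the zeros of $f'$. The number of these zeros is bounded. So a Whitney decomposition gives $\chi(z/R)=\chi_0(z)+\sum_l\chi_l(z)$, with $O(\log R)$ terms, such that:
\begin{itemize}
\item $|\chi_0|\le1$, and the support of $\chi_0$ has area $O(\rho(\alpha)^2)$;
\item $\chi_l$ is smooth and supported in a disc of centre $z_l$ and radius $\delta_l/2$, where $|z_l|\le2R$ and $\delta_l=\delta(z_l)$, and its derivatives of order $j$ are $O_j(\delta_l^{-j})$.
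\end{itemize}
Factoring $f'$ into linear factors, we see that on the support of $\chi_l$,
$$
|f'(z)|\asymp|f'(z_l)|\qquad\text{and}\qquad|f^{(i)}(z)|\ll|f'(z_l)|\,\delta_l^{1-i}\quad(i\ge1).
$$
Put $\lambda_l=1+\delta_l|f'(z_l)|$. The gradient of $\mathrm{Re}\,f$ has length $|f'|$. So the contribution of $\chi_l$ to $I(\alpha)$ is $O(\delta_l^2\lambda_l^{-2})$, trivially if $\lambda_l\le2$ and by two integrations by parts otherwise. Also $|f^{(i)}(z_l)|\ll(\lambda_l/\delta_l)^i$ for all $i\ge1$, which gives $\delta_l/\lambda_l\ll\rho(\alpha)$. This proves \eqref{EqOsc}.

Next we prove that for $1\ll\rho\le R$,
\begin{equation}\label{EqLevel}
\mathrm{vol}\{\alpha:\ 0<|\alpha|\le1,\ \rho(\alpha)\ge\rho\}\ll\rho^{-2K}\log R .
\end{equation}
If $\rho(\alpha)\ge\rho$, then by \eqref{EqRho} and Taylor's formula there is $z_0\in\rho\Z[\sqrt{-1}]$ with $|z_0|\le3R$ and $|f_\alpha^{(i)}(z_0)|\ll\rho^{-i}$ for all $i\ge1$. For fixed $z_0$ these are conditions on linear forms in $\alpha$, and we bound the volume they allow in two ways.

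The forms with $i=k_1,\dots,k_r$ make up a triangular system whose determinant is a non-zero constant. This gives the bound $O(\rho^{-2K})$. The forms with $i=1,\dots,r$ have determinant $\Delta(z_0)$, where $\Delta=\det(\varphi_j^{(i)})_{1\le i,j\le r}$. This gives the bound $O(\rho^{-r(r+1)}|\Delta(z_0)|^{-2})$. As the $k_j$ are distinct and positive, $\Delta$ has degree exactly $w=K-r(r+1)/2\ge1$. Let $d(z_0)$ be the distance from $z_0$ to the zeros of $\Delta$, so that $|\Delta(z_0)|\gg d(z_0)^w$. The two bounds combine to
$$
O\big(\rho^{-2K}(1+d(z_0)/\rho)^{-2w}\big),
$$
and summing over $z_0$ yields \eqref{EqLevel}.

Finally, split \eqref{EqFourier} into $O(\log R)$ dyadic ranges for $\rho(\alpha)$, and apply \eqref{EqOsc} and \eqref{EqLevel} in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFibres}]
The polynomials $\varphi_j'$ are linearly independent and $K>r$. So the Jacobian matrix $(\varphi_j'(x_i))$ has generic rank $r$, and $\pi_\Phi$ is dominant. For generic $b$, the map $\pi_\Phi$ is smooth along $U_b=\pi_\Phi^{-1}(b)$. Dividing $dx_1\wedge\dots\wedge dx_K$ by the pull-back of the standard volume form of $\A^r$, we get a nowhere vanishing regular form $\omega_b$ of top degree on $U_b$.

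By Lemma \ref{LemmaVolume}, the function $(1+|x|)^{-1/j}$ is integrable on $\{|\pi_\Phi(x)|\le1\}$ for every integer $j\ge1$. Almost all $b\in\C^r$ are generic. Hence, by Fubini's theorem, there is a generic $b$ with
\begin{equation}\label{EqIntegrable}
\int_{U_b}(1+|x|)^{-1/j}\,|\omega_b\wedge\overline{\omega_b}|<\infty\qquad\text{for all }j\ge1.
\end{equation}
Let $U$ be a component of $U_b$, and let $X$ be a smooth projective compactification of $U$ with simple normal crossings boundary $D$. Suppose that $\omega_b$ has a pole of order $m$ along a component of $D$, with local equation $z=0$ at a general point. Near that point $1+|x|\ll|z|^{-M}$ for some $M$. By \eqref{EqIntegrable}, the function $|z|^{M/j-2m}$ is locally integrable on $\C$ for every $j$, which forces $m\le1$. Thus $\omega_b$ is a non-zero section of $K_X+D$, and $\kb(U)\ge0$.
\end{proof}

\section{Arithmetic results}\label{SecArithmetic}

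Let $X$ be a smooth projective variety over $\Q$, and let $\Sigma$ be a finite set of primes. We write $h_A$ for a Weil height attached to a divisor $A$. For an effective divisor $D$ and a rational point $y$ outside $D$, we put
$$
N_\Sigma(D,y)=\sum_{\ell\notin\Sigma}(y\cdot D)_\ell\log\ell,
$$
where the intersection multiplicities are computed on a fixed projective model. The following is the case of $\Q$ of Vojta's main conjecture \cite[Conjecture 3.4.3]{Vojta}, written in terms of counting functions.

\begin{theorem}[Vojta's inequality, \cite{OpenAI}]\label{ThmVojta}
Let $D$ be a reduced simple normal crossings divisor on $X$, let $A$ be a big divisor, and let $\eta>0$. There is a proper Zariski closed subset $Z\subseteq X$ containing $D$ such that for all $y\in X(\Q)$ outside $Z$,
$$
h_{K_X+D}(y)\le N_\Sigma(D,y)+\eta\,h_A(y)+O(1).
$$
\end{theorem}

We use it only through the next proposition. It says that an integer point can be congruent to a point of a subvariety of large codimension only modulo a small prime.

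\begin{proposition}\label{PropGCD}
Let $Y\subseteq\A^M$ be a closed subvariety over $\Q$. Let $g,u,f_1,\dots,f_t$ be integer polynomials in $M$ variables, with $g$ dividing $u$ over $\Z$. Assume that:
\begin{itemize}
\item $Y^\circ=Y\smallsetminus\{g=0\}$ satisfies $\kb(Y^\circ)\ge0$;
\item $V=Y\smallsetminus\{u=0\}$ is smooth, and the subscheme $C$ of $V$ defined by the $f_i$ is a smooth variety of codimension $c\ge2$.
\end{itemize}
Then there is a proper closed subset $Z\subseteq Y$ with the following property. If $y\in\Z^M$ lies in $Y\smallsetminus Z$, and $\ell$ is a prime dividing every $f_i(y)$ but not $u(y)$, then
$$
(c-1)\log\ell\le\log|g(y)|+\log\max\{1,|y|\}+O(1),
$$
where the bounded term is independent of $y$ and $\ell$.
\end{proposition}

\begin{proof}
Let $\overline Y$ be the projective closure of $Y$. By resolution of singularities there are a smooth projective variety $X$ over $\Q$ and a birational morphism $\mu:X\to\overline Y$ with two properties: over $V$ it is the blow-up of $C$, and $X\smallsetminus\mu^{-1}(Y^\circ)$ is a reduced simple normal crossings divisor $D$. Let $E$ be the closure in $X$ of the exceptional divisor over $C$.

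As $\kb(Y^\circ)\ge0$, for some $a\ge1$ there is a non-zero section $\omega$ of $a(K_X+D)$ defined over $\Q$. It gives a regular $a$-canonical form on $V\smallsetminus C$, which extends to $V$ because $c\ge2$. So $\omega$ vanishes along $E$ to order at least $a(c-1)$. For rational points outside the divisor of $\omega$ we deduce
\begin{equation}\label{EqLower}
h_{K_X+D}\ge(c-1)h_E-O(1).
\end{equation}
On $\mu^{-1}(Y)$ the function $g$ is regular and vanishes along $D$. Since $D$ is reduced, $\mathrm{div}(g)\ge D$ there.

Spread out $X$, $\mu$, $D$ and $E$ over the complement of a finite set of primes $\Sigma$, so that this inequality of divisors and the description of $\mu$ over $V$ remain valid. Let $y$ and $\ell$ be as in the statement. Then $g(y)$ is a non-zero integer, so we may assume $\ell\notin\Sigma$. By including $C$ in $Z$, we may regard $y$ as a point of $X$.

As $y$ is integral, the corresponding section of the model stays over $\A^M$. Therefore
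$$
N_\Sigma(D,y)\le\log|g(y)|.
$$
At $\ell$ the section lies over $\{u\ne0\}$, where the $f_i$ generate the ideal of $E$. So $(y\cdot E)_\ell\ge1$, and $h_E(y)\ge\log\ell-O(1)$. Now combine these two bounds with \eqref{EqLower} and Theorem \ref{ThmVojta}, taking $\eta=1$ and $A$ the pull-back of a hyperplane.
\end{proof}

To verify the hypothesis on $\kb$ we will need the following known facts.

\begin{lemma}\label{LemmaKodaira}
Let $U$, $U'$ and $B$ be complex varieties.
\begin{itemize}
\item[(a)] If there is a dominant generically finite morphism $U'\to U$, then $\kb(U')\ge\kb(U)$.
\item[(b)] $\kb(U\times U')=\kb(U)+\kb(U')$.
\item[(c)] Let $U\to B$ be a dominant morphism with irreducible general fibres, and let $W$ be a very general fibre. Then $\kb(U)\le\kb(W)+\dim B$.
\item[(d)] If $B$ is of log general type, then equality holds in \textup{(c)}.
\end{itemize}
\end{lemma}

Items (a), (b) and (c) are in \cite[Chapter 11]{Iitaka}. Item (d) is the addition theorem of Maehara \cite{Maehara}; see also \cite{Fujino}. The singular case reduces to the smooth one, because a resolution of $U$ induces a resolution of the general fibre. By (a), every sufficiently small dense open subset of a variety is of log general type, since it admits a dominant generically finite map to a power of $\A^1\smallsetminus\{0,1\}$.

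We now come to the counting theorem on which Theorem \ref{ThmIntro} rests.

\begin{theorem}\label{ThmMain}
Let $\pi:\A^n\to\A^r$ be a dominant morphism over $\Q$. Assume that for generic $b\in\C^r$, every irreducible component of $\pi^{-1}(b)$ has $\kb\ge0$. For every $\eps>0$ there are a non-zero polynomial $G\in\Z[x_1,\dots,x_n]$ and a constant $C_\eps$ such that for all $N\ge1$ and all $b\in\Q^r$,
$$
\#\{x\in\Z^n:\ |x|\le N,\ \pi(x)=b,\ G(x)\ne0\}\le C_\eps N^\eps .
$$
\end{theorem}

\begin{remark}
The polynomial $G$ cannot be omitted. For $\Phi=(z,z^3)$, the fibre of $\pi_\Phi$ over the origin contains all the points $(x,-x,y,-y)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that the conclusion fails for some $\eps>0$. List the non-zero integer polynomials as $G_1,G_2,\dots$. For each $\nu$ we find $N_\nu\ge1$ and a set $T_\nu\subseteq\Z^n\cap[-N_\nu,N_\nu]^n$, contained in a fibre of $\pi$, such that $\#T_\nu\ge\nu N_\nu^\eps$ and $G_1\cdots G_\nu$ has no zero in $T_\nu$. In particular $N_\nu\to\infty$. We will pass to subsequences and discard finitely many $\nu$ without changing notation.

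\medskip
\emph{Step 1: the smallest varieties containing many points.} Let $d$ be the least integer with the following property: there are $\delta$ and $\eps'>0$ such that, for infinitely many $\nu$, some closed subvariety $W_\nu\subseteq\A^n_\C$ of dimension $d$ and degree at most $\delta$ contains at least $N_\nu^{\eps'}$ points of $T_\nu$. Clearly $1\le d\le n$. We keep only these $\nu$, and we replace $T_\nu$ by $T_\nu\cap W_\nu$ and $\eps$ by $\eps'$. Thus $\#T_\nu\ge N_\nu^\eps$. By B\'ezout's theorem and the minimality of $d$ we have:
\begin{itemize}
\item[$(*)$] Given $\delta'$ and $\eta>0$, for all large $\nu$, every complex polynomial of degree at most $\delta'$ which is not identically zero on $W_\nu$ has fewer than $N_\nu^\eta$ zeros in $T_\nu$.
\end{itemize}
In particular $\pi$ is constant on $W_\nu$, and a polynomial of degree at most $\delta$ vanishes on $W_\nu$ if and only if it vanishes on $T_\nu$.

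\medskip
\emph{Step 2: a family.} A variety of degree at most $\delta$ is cut out, as a set, by the polynomials of degree at most $\delta$ that vanish on it \cite{Heintz}. For $W_\nu$, these polynomials are the solutions of a linear system with integer coefficients bounded by $N_\nu^\delta$. By Cramer's rule, $W_\nu$ is the zero set of a fixed number of integer polynomials of degree at most $\delta$, with coefficients of size $N_\nu^{O(1)}$. Let $s_\nu\in\Z^L$ be the list of all these coefficients.

Let $S\subseteq\A^L_\C$ be a minimal closed set containing $s_\nu$ for infinitely many $\nu$, and keep only these $\nu$. Then $S$ is irreducible, and each proper closed subset of $S$ contains $s_\nu$ for only finitely many $\nu$. Being the closure of a set of rational points, $S$ is a variety over $\Q$.

Consider the reduced closed subscheme of $S\times\A^n$ defined by the equations with coefficients $s\in S$. Its fibres over the dense set $\{s_\nu\}$ are geometrically irreducible of dimension $d$. By constructibility \cite[\S9]{EGA}, the same holds for the generic fibre, which is also geometrically reduced as we are in characteristic $0$. Hence there is $g\in\Z[s]$ such that
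\begin{itemize}
\item $S^\circ=S\smallsetminus\{g=0\}$ is non-empty, smooth and of log general type;
\item the restriction $\Wcal\to S^\circ$ of our family is flat, with geometrically integral fibres $W_s$ of dimension $d$.
\end{itemize}
We have $W_{s_\nu}=W_\nu$. All the fibre powers $\Wcal^m$ over $S^\circ$ are varieties. By Chevalley's theorem, each non-empty open subset of $\Wcal^m$ meets the fibre $W_\nu^m$ for all large $\nu$.

The identity $\pi(x)=\pi(x')$ holds on each $W_\nu^2$, and so on $\Wcal^2$. By flat descent there is a morphism $\beta:S^\circ\to\A^r$ with $\pi(x)=\beta(s)$ for all $(s,x)\in\Wcal$. Moreover the projection $\Wcal\to\A^n$ is dominant, since its image contains the sets $T_\nu$ and hence lies in the zero set of no $G_i$.

\medskip
\emph{Step 3: we have $\kb(\Wcal^m)\ge0$ for all $m\ge1$.} Let $(s,x)$ be a generic complex point of $\Wcal$. Then $s$, $x$ and $b=\pi(x)$ are generic. Both projections from $\Wcal$ are smooth at $(s,x)$, the map $\pi$ is smooth at $x$, and so $\beta$ is smooth at $s$. Let $U$ be the component of $\pi^{-1}(b)$ through $x$. The surjection $T_{(s,x)}\Wcal\to T_x\A^n$ of tangent spaces induces a surjection
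$$
T_s\beta^{-1}(b)\longrightarrow T_xU/T_xW_s .
$$
Choose a complex subvariety $S'\subseteq\beta^{-1}(b)$, smooth at $s$, whose tangent space at $s$ maps isomorphically onto $T_xU/T_xW_s$. Let $\Wcal'$ be the restriction of $\Wcal$ to $S'$. It is a variety, and the projection $\Wcal'\to U$ is \'etale at $(s,x)$. Lemma \ref{LemmaKodaira}(a) gives $\kb(\Wcal')\ge\kb(U)\ge0$. By (c), $\kb(W_{s'})\ge0$ for very general $s'\in S'$.

Since $S'$ contains the generic point $s$, its very general points are generic points of $S^\circ$. So all the fibres of $\Wcal$ over generic points have $\kb\ge0$. By (b) the same is true for $\Wcal^m\to S^\circ$, and (d) proves the claim.

\medskip
\emph{Step 4: many congruent points.} Choose $v\in\Z[s,x]$, divisible by $g$ over $\Z$ and not identically zero on $\Wcal$, such that $\Wcal\to S^\circ$ is smooth where $v\ne0$. By $(*)$, for large $\nu$ we have $v(s_\nu,x)\ne0$ for at least half of the $x\in T_\nu$.

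Put $\theta=\eps/(2n)$. Each non-zero integer $v(s_\nu,x)$ has size $N_\nu^{O(1)}$, so it has $O(1)$ prime factors in $[N_\nu^\theta,2N_\nu^\theta]$. The number of primes in this interval tends to infinity. Hence one of them, say $\ell_\nu$, does not divide $v(s_\nu,x)$ for at least a quarter of the $x\in T_\nu$. Sorting these $x$ by their residue modulo $\ell_\nu$, we obtain $T_\nu'\subseteq T_\nu$ such that
\begin{equation}\label{EqClass}
\#T_\nu'\gg N_\nu^{\eps/2},\qquad x\equiv x'\ (\mathrm{mod}\ \ell_\nu)\quad\text{and}\quad\ell_\nu\nmid v(s_\nu,x)\qquad\text{for all }x,x'\in T'_\nu .
\end{equation}

\medskip
\emph{Step 5: the contradiction.} Choose a constant $A_0$ such that for all large $\nu$,
$$
\log|g(s_\nu)|+\log\max\{N_\nu,|s_\nu|\}\le A_0\log N_\nu .
$$
Only now do we fix an integer $m\ge3$ with $(m-2)\theta>A_0$.

Let $Y$ be the closure of $\Wcal^m$ in $\A^L\times(\A^n)^m$, with coordinates $(s,x^{(1)},\dots,x^{(m)})$. We apply Proposition \ref{PropGCD} with the polynomial $g(s)$, with $u=\prod_jv(s,x^{(j)})$, and with the coordinates of the vectors $x^{(j)}-x^{(1)}$ as the $f_i$. Here $Y^\circ=\Wcal^m$ has $\kb\ge0$ by Step 3. The open set $V$ is smooth over $S^\circ$, and $C$ is its small diagonal, which is smooth of codimension $c=(m-1)d\ge m-1$. Let $Z$ be the resulting proper closed subset of $Y$, and let $H$ be a polynomial that vanishes on $Z$ but not on $Y$.

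For large $\nu$, the polynomial $H(s_\nu,\cdot)$ is not identically zero on $W_\nu^m$. We claim that it is not identically zero on $(T_\nu')^m$. Indeed, start from a point of $W_\nu^m$ where it is non-zero, and treat the $m$ entries one at a time. With the other entries fixed, $H$ is a polynomial of bounded degree which is not identically zero on $W_\nu$. By $(*)$ and \eqref{EqClass}, we can move the given entry into $T_\nu'$ while keeping $H$ non-zero.

We thus obtain an integer point $(s_\nu,x^{(1)},\dots,x^{(m)})$ of $Y\smallsetminus Z$ with all $x^{(j)}\in T'_\nu$. By \eqref{EqClass}, Proposition \ref{PropGCD} applies to this point and the prime $\ell_\nu$. It gives
$$
(m-2)\theta\log N_\nu\le(c-1)\log\ell_\nu\le A_0\log N_\nu+O(1),
$$
which is false for large $\nu$.
\end{proof}

\section{Applications}\label{SecApplications}

It remains to turn Theorem \ref{ThmMain} into estimates for exponential sums.

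\begin{proof}[Proof of Theorem \ref{ThmIntro}(i)]
By H\"older's inequality and the bound $\|F\|_\infty\ll N^{1/2}\|a\|_2$, it is enough to treat $p=2K$. We normalize $\|a\|_2=1$.

Suppose first that $K=r(r+1)/2$, that is, $k_j=j$ for all $j$. Up to a term independent of $n$, we have $\alpha\cdot\Phi(n)=(M\alpha)\cdot(n,\dots,n^r)$ for a non-singular integer matrix $M$. As $M$ preserves the Haar measure of $\T^r$, we may assume that $\Phi(n)=(n,\dots,n^r)$. For this curve the bound $\|F\|_{r(r+1)}\ll_\eps N^\eps$ is the theorem of Bourgain, Demeter and Guth \cite{BDG}.

Now let $K>r(r+1)/2$. By Theorem \ref{ThmFibres} we may apply Theorem \ref{ThmMain} to $\pi_\Phi$. Let $G$ and $C_\eps$ be as in that theorem, and let $D=\deg G$. Fix a prime $q$ with
\begin{equation}\label{EqPrime}
(D+1)^{2K}\le q^\eps .
\end{equation}
For a residue class $\xi$ modulo a power of $q$, write
$$
F_\xi(\alpha)=\sum_{|n|\le N,\ n\in\xi}a_n\,e(\alpha\cdot\Phi(n)),\qquad w_\xi=\sum_{|n|\le N,\ n\in\xi}|a_n|^2 .
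$$

Fix a class $\xi=n_0+q^j\Z$. It is the disjoint union of the classes $\xi_c=n_0+q^jc+q^{j+1}\Z$ for $c\in\Z/q\Z$. Let $G_\xi(y)$ be the polynomial $G(n_0+q^jy_1,\dots,n_0+q^jy_K)$ divided by the largest power of $q$ that divides all its coefficients. Its reduction modulo $q$ is non-zero and has degree at most $D$. Call a tuple $(c_1,\dots,c_K)$ \emph{admissible} if $G_\xi(c_1,\dots,c_K)\not\equiv0\pmod q$.

For an admissible tuple, $G$ has no zero in $\xi_{c_1}\times\dots\times\xi_{c_K}$. So when we expand $F_{\xi_{c_1}}\cdots F_{\xi_{c_K}}$, each frequency occurs at most $C_\eps N^\eps$ times. Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{EqMultilinear}
\int_{\T^r}|F_{\xi_{c_1}}\cdots F_{\xi_{c_K}}|^2\le C_\eps N^\eps\,w_{\xi_{c_1}}\cdots w_{\xi_{c_K}} .
\end{equation}

Given $\alpha\in\T^r$, put $F^*=\max_c|F_{\xi_c}(\alpha)|$, and let $B$ be the set of $c$ with $|F_{\xi_c}(\alpha)|\ge F^*/q$. There are two possibilities:
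\begin{itemize}
\item If $\#B\le D$, then $|F_\xi(\alpha)|\le(D+1)F^*$.
\item If $\#B>D$, then $G_\xi$ is not identically zero modulo $q$ on $B^K$. So $B^K$ contains an admissible tuple, and for this tuple $|F_\xi(\alpha)|\le qF^*\le q^2\prod_i|F_{\xi_{c_i}}(\alpha)|^{1/K}$.
\end{itemize}
Therefore, at every point of $\T^r$,
$$
|F_\xi|^{2K}\le(D+1)^{2K}\sum_c|F_{\xi_c}|^{2K}+q^{4K}\sum_{\text{admissible}}|F_{\xi_{c_1}}\cdots F_{\xi_{c_K}}|^2 .
$$
Put $U_j=\sum_{\xi\bmod q^j}\|F_\xi\|_{2K}^{2K}$. We integrate the last inequality and sum over $\xi$. By \eqref{EqPrime}, \eqref{EqMultilinear} and $\sum_\xi w_\xi^K\le1$, we get
$$
U_j\le q^\eps U_{j+1}+C_\eps q^{4K}N^\eps .
$$
Let $J$ be the least integer with $q^J>2N$. Each class modulo $q^J$ contains at most one $n$ with $|n|\le N$, so $U_J\le1$. Iterating, we find
$$
\|F\|_{2K}^{2K}=U_0\ll_{\Phi,\eps}q^{J\eps}N^\eps\ll_{\Phi,\eps}N^{2\eps}.
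$$
As $\eps>0$ is arbitrary, this proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIntro}(ii)]
Let $k=\deg P$, so that $K=k+1$. By splitting the sum, and replacing $P(z)$ by $P(-z)$ if necessary, we may assume that $a_n$ is supported in $1\le n\le N$. We may also assume that $\|a\|_2=1$ and that $N$ is large. Then $|F|\le N^{1/2}$. It suffices to prove that for every $\eps>0$ and $R\ge1$,
\begin{equation}\label{EqWeak}
\mathrm{vol}\{|F|\ge N^{1/2}/R\}\ll_\eps R^{2k+2+\eps}N^{-k-1},
\end{equation}
since we can then take $\eps<p-2k-2$ and sum over dyadic $R$. For any fixed $\delta>0$, the range $R\ge N^\delta$ of \eqref{EqWeak} follows from (i) at the exponent $2k+2$. So we assume $R\le N^\delta$, where $\delta$ is small in terms of $k$ and $\eps$.

Let $\eta>0$ be small in terms of $\eps$, and put $S(x,t)=\sum_{n=1}^Ne(nx+P(n)t)$. We use the following standard property of Weyl sums, where $\|\cdot\|$ is the distance to the nearest integer. There is $\sigma>0$ such that if $1\le T\le N^\sigma$ and $|S(x,t)|\ge N/T$, then
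\begin{equation}\label{EqWeyl}
\|qt\|\ll T^{k+\eta}N^{-k}\quad\text{for some positive integer }q\ll T^{k+\eta}.
\end{equation}
Indeed, let $\alpha_j$ be the coefficient of $n^j$ in the phase. By \cite[Theorem 5.1]{Baker} there are integers $q\ge1$ and $b_1,\dots,b_k$ with no common factor such that $Q_0=q+\sum_jN^j|q\alpha_j-b_j|$ is $O(N^{(k+1)\sigma})$. By \cite[Theorems 7.1--7.3]{Vaughan} we have $|S(x,t)|\ll NQ_0^{-1/(k+\eta)}+Q_0$, and the last term is negligible for small $\sigma$. So $Q_0\ll T^{k+\eta}$, and \eqref{EqWeyl} follows because $\alpha_k$ is a fixed non-zero integer multiple of $t$.

Take $T=8R^2$ and $Q=C_0R^{2k+2\eta}$, with $C_0$ a large constant. Then $\sup_x|S(x,t)|\le N/(8R^2)$ for all $t$ outside
$$
\mathfrak M=\{t\in\T:\ \|qt\|\le QN^{-k}\text{ for some }1\le q\le Q\}.
$$
Put $\lambda=N^{1/2}/R$. Let $E$ be obtained by thickening $\{|F|\ge\lambda\}$ by $1/(4\pi NR)$ in the $x$ direction. As $|\partial_xF|\le2\pi N^{3/2}$, we have $|F|\ge\lambda/2$ on $E$. Write $|E|$ for the measure of $E$, and $\gamma(t)^2$ for the measure of its slice at time $t$, with $\gamma\ge0$. Non-empty slices have measure $\gg1/(NR)$, so
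\begin{equation}\label{EqGamma}
\|\gamma\|_2^2=|E|\qquad\text{and}\qquad\|\gamma\|_1^2\ll NR\,|E|^2 .
\end{equation}
Let $f=1_EF/|F|$ and $f_t=f(\cdot,t)$. By the Cauchy--Schwarz inequality,
$$
\frac{\lambda^2|E|^2}{4}\le\sum_{n=1}^N|\widehat f(n,P(n))|^2=\iint\sum_{n=1}^N\widehat{f_t}(n)\,\overline{\widehat{f_{t'}}(n)}\,e\big(P(n)(t'-t)\big)\,dt\,dt' .
$$
The inner sum has absolute value at most $\gamma(t)^2\gamma(t')^2\sup_x|S(x,t'-t)|$. So the pairs with $t'-t\notin\mathfrak M$ contribute at most $\lambda^2|E|^2/8$. By Parseval's identity the inner sum is also at most $\gamma(t)\gamma(t')$. Hence
$$
\lambda^2|E|^2\le8\iint1_{\mathfrak M}(t'-t)\,\gamma(t)\gamma(t')\,dt\,dt' .
$$
With $H=\lfloor N^k/(4Q)\rfloor$, the Fej\'er kernel provides the majorant
$$
1_{\mathfrak M}(t)\ll\frac1H\sum_{q\le Q}\sum_{|h|<H}\Big(1-\frac{|h|}{H}\Big)e(hqt).
$$
Writing $\tau_Q(m)$ for the number of positive integers $q\le Q$ dividing $m$, we deduce
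\begin{equation}\label{EqDivisor}
\lambda^2|E|^2\ll QN^{-k}\sum_{|m|\le N^k}\tau_Q(m)\,|\widehat\gamma(m)|^2 .
\end{equation}
Let $M=\lceil4/\eta\rceil+1$. For small $\delta$ and large $N$ we have $Q^M\le N^k$. The divisor bound then gives
$$
\sum_{|m|\le N^k}\tau_Q(m)^M\ll\sum_{q_1,\dots,q_M\le Q}\frac{N^k}{\mathrm{lcm}(q_1,\dots,q_M)}\ll QN^k .
$$
So the sum of $\tau_Q(m)$ over those $|m|\le N^k$ with $\tau_Q(m)>Q^\eta$ is $O(Q^{-3}N^k)$. By \eqref{EqGamma}, these $m$ contribute
$$
O(Q^{-2}NR\,|E|^2)=O(C_0^{-2}\lambda^2|E|^2)
$$
to \eqref{EqDivisor}. The implied constants do not depend on $C_0$, so for large $C_0$ this term can be absorbed in the left side. The other $m$ contribute $O(Q^{1+\eta}N^{-k}|E|)$. We conclude that $|E|\ll R^2Q^{1+\eta}N^{-k-1}$, which gives \eqref{EqWeak} when $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroBourgain}]
Apply Theorem \ref{ThmIntro}(i) to $\Phi=(z,z^k)$, with $p=2K=2k+2$.
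\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroAiry}]
If $u_0=\sum a_ne^{inx}$, then $u=\sum a_ne^{i(nx+n^3t)}$. Split $u$ into pieces $u_N$ with $1+|n|\asymp N$, for $N$ dyadic. The first estimate follows from Corollary \ref{CoroBourgain}, used with $k=3$ and $\eps/2$, together with the triangle and Cauchy--Schwarz inequalities. For the second, the Littlewood--Paley inequality in $x$ and Minkowski's inequality give $\|u\|_p^2\ll\sum_N\|u_N\|_p^2$. Each term is bounded by Theorem \ref{ThmIntro}(ii).
\end{proof}

\end{document}
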